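\documentclass{amsart}
\usepackage{amssymb,mathrsfs}
\usepackage[margin=1.25in]{geometry}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\M}{\mathcal M}
\newcommand{\ZZ}{\mathcal Z}
\newcommand{\CC}{\mathcal C}
\newcommand{\YY}{\mathcal Y}
\newcommand{\HH}{\mathcal H}
\newcommand{\KK}{\mathscr K}
\newcommand{\m}{\mathfrak m}
\newcommand{\n}{\mathfrak n}
\newcommand{\p}{\mathfrak p}
\newcommand{\q}{\mathfrak q}
\newcommand{\Fil}{\operatorname{Fil}}
\newcommand{\CH}{\operatorname{CH}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\Or}{\mathrm O}
\newcommand{\hor}{\mathrm{hor}}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[subsection]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{BigTheorem}{Theorem}
\renewcommand{\theBigTheorem}{\Alph{BigTheorem}}
\theoremstyle{definition}
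\newtheorem{Def}[Thm]{Definition}
\renewcommand{\labelenumi}{(\alph{enumi})}

\begin{document}

\title{Vertical components of special cycles on orthogonal Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A special cycle on the integral model of an orthogonal Shimura variety may have irreducible components in characteristic $p$, and these are often nonreduced and of excess dimension. At an odd prime of good reduction we determine this vertical part, for Shimura varieties of every dimension and cycles of every codimension. We give a sharp criterion for flatness, compute the multiplicity of each vertical component of the expected dimension, and in general write the derived class of the cycle as the closure of its generic fiber plus an explicit combination of Chern classes on Deligne--Lusztig varieties. The coefficients are weighted counts of lattices. They extend the Gross--Keating formula from isolated points to components of any dimension.
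\end{abstract}

\maketitle

\section{Introduction}

Let $p$ be an odd prime, let $W$ be the Witt ring of $k=\F_p^{\mathrm{alg}}$, and let $V$ be a self-dual quadratic $\Z_{(p)}$-module of signature $(n,2)$, with $n\ge1$. The Shimura variety of $\mathrm{GSpin}(V)$, with hyperspecial level at $p$ and sufficiently small level away from $p$, has a smooth model $\M$ over $W$ of dimension $n+1$. It carries a Hodge line bundle $\omega$ and a Kuga--Satake abelian scheme $A$. Each point $z$ has a positive definite $\Z_{(p)}$-lattice $V(A_z)$ of special endomorphisms.

Fix a positive definite lattice $L$ of rank $r$, with $1\le r\le n+1$. The \emph{special cycle} $\ZZ(L)\to\M$ classifies isometric maps $L\to V(A_z)$. It is locally an intersection of $r$ divisors, and so has a derived class
$$
\CC(L)\in \CH_{n+1-r}(\ZZ(L)).
$$
The generic fiber of $\ZZ(L)$ is a union of smaller Shimura varieties, and we write $\ZZ(L)^\hor$ for its closure. The remaining, \emph{vertical}, components can be nonreduced and can have dimension greater than $n+1-r$. The problem is to find these components and to compute the vertical part $\CC(L)-[\ZZ(L)^\hor]$.

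The classes $\CC(L)$ are the basic objects of Kudla's program \cite{Kud}, and Howard and Madapusi \cite{HM2} proved that they give the coefficients of a Siegel modular form; see also \cite{Mad1}. Explicit descriptions of their vertical parts have been confined to isolated points and to small $n$. When $r=n+1$ the length of an isolated point is given by the formula of Gross and Keating \cite{GK}, as shown in \cite{KR1,KR2,BY}. Kudla and Rapoport \cite{KR1,KR2} described the supersingular points of special cycles for $n=2,3$. Terstiege \cite{Ter1,Ter2} computed multiplicities of vertical curves for $n=2$ and for Picard modular surfaces. For general $n$, Li and Zhang \cite{LZ} computed the degree of $\CC(L)$ when $r=n+1$; see \cite{Li} for totally real base fields. Their proof involves the vertical part for $r=n$, but controls it through a Fourier transform rather than computing it. In this article we compute the vertical part for all $n$ and $r$.

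We begin with the components themselves.

\begin{BigTheorem}\label{ThmA}\
\begin{enumerate}
\item If there is an injective isometry $L/pL\to V/pV$, then $\ZZ(L)$ is a flat local complete intersection over $W$.
\item If there is none, the vertical components of $\ZZ(L)$ are exactly the irreducible components of its supersingular locus. They have a common dimension, which is at least $n+1-r$.
\end{enumerate}
\end{BigTheorem}

\begin{proof}
See Proposition \ref{Prop:flat}.
\end{proof}

In particular every special cycle with $r\le (n+1)/2$ is flat, while for each $r\ge(n+3)/2$ some are not. Flatness results for small $r$ are proved in \cite{HM2,Mad2}; the range in \cite{Mad2} is $r\le(n-4)/2$.

If $z$ is supersingular then $\Lambda=V(A_z)$ is a \emph{vertex lattice}: it has rank $n+2$ and satisfies $p\Lambda^\vee\subset\Lambda\subset\Lambda^\vee$. The quotient $U_\Lambda=\Lambda/p\Lambda^\vee$ is a nondegenerate quadratic space over $\F_p$. For $L\subset\Lambda$, let $U(L,\Lambda)\subset U_\Lambda$ be the orthogonal complement of the image of $L$.

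\begin{BigTheorem}\label{ThmB}
Suppose that $\ZZ(L)$ has a vertical component of dimension $n+1-r$, and let $\Lambda\supset L$ be the lattice of special endomorphisms at a general point of it. The multiplicity of this component is
$$
\sum_{L\subset L'\subset \Lambda\cap L_\Q}\big|\Or(U(L',\Lambda))\big| ,
$$
where $L'$ runs over all intermediate lattices. Each term equals $1$, $2$ or $2(p+1)$, according as $U(L',\Lambda)$ has dimension $0$, $1$ or $2$.
\end{BigTheorem}

\begin{proof}
See Corollary \ref{Cor:mult}.
\end{proof}

To treat components of excess dimension, let $\pi:\YY(L)\to\ZZ(L)$ be the finite morphism which classifies vertex lattices $\Lambda$ with $L\subset\Lambda\subset V(A_z)$. Each connected component $Y$ of $\YY(L)$ has an associated lattice $\Lambda_Y\supset L$, and is a smooth projective variety of Deligne--Lusztig type \cite{HP}. Its \emph{excess}
$$
j(\Lambda_Y)=\dim Y-(n+1-r)
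$$
depends only on $\Lambda_Y$ and $r$. Given $L\subset \Lambda$, abbreviate $U=U(L,\Lambda)$ and $j=j(\Lambda)$, and let $\mathbb H$ be the hyperbolic plane over $\F_p$. If $U$ is nondegenerate and $j\ge0$, set
\begin{equation}\label{weight}
a(L,\Lambda)=|\Or(U)|\cdot\#\{\text{totally isotropic $j$-dimensional subspaces of } U\perp\mathbb H^{j}\}.
\end{equation}
In all other cases set $a(L,\Lambda)=0$. Our main result is the following.

\begin{BigTheorem}\label{ThmC}
For every $L$ of rank $1\le r\le n+1$ we have, in $\CH_{n+1-r}(\ZZ(L))$,
$$
\CC(L)=[\ZZ(L)^\hor]+\sum_{Y}\Big(\sum_{L\subset L'\subset\Lambda_Y\cap L_\Q}a(L',\Lambda_Y)\Big)\cdot\pi_*\big(c_1(\omega^{-1})^{j(\Lambda_Y)}\cap[Y]\big),
$$
where $Y$ runs over the connected components of $\YY(L)$ of nonnegative excess.
\end{BigTheorem}

\begin{proof}
See Corollary \ref{Cor:main}.
\end{proof}

The identity holds with integer coefficients, and on $\ZZ(L)$ itself rather than only after pushing forward to $\M$. Examples are given in \S\ref{ss:examples}.

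The proof has three steps. First we show that the equations of all special divisors through a supersingular point are the values of one homomorphism from $V(A_z)$ to a one-dimensional formal group. Next we factor these equations using level structures on the formal group. This computes the multiplicities for the \emph{critical} lattices, which are those at the boundary of the range of flatness. Finally we write $\CC(L)$ as a sum of primitive classes. Each primitive class is either horizontal or is the pullback of a critical one from a larger Shimura variety, and the pullback is an excess intersection of smooth varieties.

Several of these ideas have earlier sources. Equations for deformation loci are extracted from the Frobenius of a universal display by Kudla--Rapoport \cite{KR3} and Howard \cite{How}. Our homomorphism is an analogue of Artin's map from the Picard group of a K3 surface to its formal Brauer group \cite{Art}, and the formal group is built by Zink's method \cite{Zi2}. The level structures are Drinfeld's \cite{Dr}, and the linear algebra of \S\ref{ss:hasse} is that of Ogus's characteristic subspaces \cite{Og}. Primitive classes of rank one are Terstiege's difference divisors, which Zhu \cite{Zhu} proved to be regular. The corresponding decomposition of local densities is due to Cho and Yamauchi \cite{CY}. Passage to a larger Shimura variety is used systematically in \cite{AGHM,HM2}.

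\subsection{Notation}

Set $m=n+2$. Quadratic forms are denoted $Q$, and $\langle x,y\rangle=Q(x+y)-Q(x)-Q(y)$. A \emph{lattice} is a free $\Z_{(p)}$-module of finite rank with a positive definite $\Z_{(p)}$-valued quadratic form. An \emph{overlattice} of $L$ is a lattice $L'$ with $L\subset L'\subset L_\Q$; there are finitely many. A nondegenerate quadratic space of even dimension is \emph{split} if it has a Lagrangian subspace.

An integral scheme of finite type over $W$ has its usual dimension if it lies over $k$, and otherwise has dimension one more than its generic fiber. We use intersection theory over $W$ as in \cite[\S20.1]{Ful}, and form Chow groups one connected component at a time. Normal cones and refined Gysin maps are used for unramified morphisms, which are closed immersions \'etale locally; see \cite[\S6.6]{Ful} and \cite{Vis}.

\section{Preliminaries}

In \S\ref{ss:cycles} and \S\ref{ss:ss} we collect the known facts about special cycles and supersingular points which we need. In \S\ref{ss:flat} we deduce Theorem \ref{ThmA} from them.

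\subsection{Special cycles}\label{ss:cycles}

For a connected $\M$-scheme $T$, let $V(A_T)\subset\mathrm{End}(A_T)\otimes\Z_{(p)}$ be the lattice of special endomorphisms, with $Q(x)=x\circ x$. For a lattice $L$ of any rank $r$, the $T$-points of $\ZZ(L)$ are the isometric maps $L\to V(A_T)$. The following facts are found in \cite{MP}, \cite[\S2]{AGHM}, \cite[\S6]{HM1} and \cite[\S2]{HM2}.

\begin{enumerate}
\item $\ZZ(L)$ is a disjoint union of finite unramified $\M$-schemes. Its generic fiber is smooth of pure dimension $n-r$. For an overlattice $L'$ the map $\ZZ(L')\to\ZZ(L)$ is a closed immersion.

\item The de Rham realization of $V$ is a filtered vector bundle with $\Fil^1=\omega$. The obstruction to extending a special endomorphism $x$ over a thickening with square-zero ideal $J$ is a section of $J\otimes\omega^{-1}$, functorial and linear in $x$. Hence the conormal sheaf of $\ZZ(L)\to\M$ is a quotient of $L\otimes\omega$. By the Kodaira--Spencer isomorphism, $\ZZ(L)$ is smooth over $W$ of relative dimension $n-r$ at every $k$-point where $L\otimes k\to\Fil^0/\Fil^1$ is injective.

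\item If $z$ is a geometric point of characteristic $0$, then $V(A_z)\otimes\Z_p$ is isometric to a direct summand of $V\otimes\Z_p$. If $z\in\M(k)$, the crystalline realization is a self-dual quadratic $W$-module $N$ of rank $m$, with a Frobenius $F$ on $N[1/p]$. Its Hodge slopes are $(-1,0,\dots,0,1)$, and $\Fil^1\subset N/pN$ is the image of $pF^{-1}N$. The module $V(A_z)\otimes\Z_p$ is a direct summand of $N^{F=1}$.

\item Let $S$ be a self-dual lattice, and mark with $\sharp$ the objects attached to $V^\sharp=V\perp S$. There is a morphism $i:\M\to\M^\sharp$ with $i^*\omega^\sharp=\omega$, such that $V(A_T^\sharp)=V(A_T)\perp S$ for every connected $\M$-scheme $T$. The induced map $\M\to\ZZ^\sharp(S)$ is \'etale. Thus $i$ is \'etale locally a regular immersion with conormal bundle $S\otimes\omega$.
\end{enumerate}

For given $V$ we will use only finitely many $S$, and we take the level small enough that each $\M^\sharp$ is a scheme.

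Define $\CC(L)$ in terms of the Segre class of the normal cone by
$$
\CC(L)=\big\{c(\omega^{-1})^r\cap s(\ZZ(L),\M)\big\}_{n+1-r}.
$$
If $x_1,\dots,x_r$ is a basis of $L$, then $\ZZ(L)$ is open and closed in the fiber product over $\M$ of the divisors $\ZZ(\Z_{(p)}x_i)$. By \cite[Proposition 6.1]{Ful}, $\CC(L)$ is the corresponding part of their refined intersection product. It is thus the Chow-theoretic form of the derived classes of \cite{LZ,HM2,Mad1}.

By (b), every irreducible component of $\ZZ(L)$ has dimension at least $n+1-r$. If all have exactly this dimension, then $\ZZ(L)$ is a local complete intersection and $\CC(L)=[\ZZ(L)]$.

\subsection{The supersingular locus}\label{ss:ss}

Let $\mathbb V$ be the positive definite rational quadratic space which is isomorphic to $V_\Q$ at every prime other than $p$. It has the same determinant as $V_\Q$. A \emph{vertex lattice} is a lattice $\Lambda$ with $\Lambda_\Q\cong\mathbb V$ and $p\Lambda^\vee\subset\Lambda$. Its \emph{type} $t_\Lambda$ is the dimension of $\Omega_\Lambda=\Lambda^\vee/\Lambda$, which we equip with the form $pQ$. (The vertex lattices of \cite{HP} are the duals of the $p$-adic completions of ours.) We need the following results of Howard--Pappas \cite{HP}. The reducedness in (c) is due to Li--Zhu \cite{LiZhu}.

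\begin{enumerate}
\item The type $t_\Lambda$ is even and positive, and $\Omega_\Lambda$ is not split.
\item A point $z\in\M(k)$ is supersingular if and only if $V(A_z)$ has rank $m$. In this case $V(A_z)$ is a vertex lattice and $V(A_z)\otimes\Z_p=N^{F=1}$.
\item For a vertex lattice $\Lambda$, the scheme $\ZZ(\Lambda)$ is a disjoint union of smooth projective $k$-varieties of dimension $t_\Lambda/2-1$. On a dense open subset of it we have $V(A_z)=\Lambda$.
\end{enumerate}

Comparing dimensions and determinants gives
\begin{equation}\label{witt}
V/pV\cong U_\Lambda\perp\Omega_\Lambda .
\end{equation}
Every overlattice of $\Lambda$ is a vertex lattice. The vertex lattices contained in $\Lambda$ are the preimages of the subspaces $I^\perp\subset U_\Lambda$ with $I$ totally isotropic, and the one attached to $I$ has type $t_\Lambda+2\dim I$.

Let $\YY(L)$ classify $T$-points of $\ZZ(L)$ together with an \'etale locally constant sheaf of vertex lattices $\Lambda$ satisfying $L\subset\Lambda\subset V(A_T)$. It is the disjoint union, over isomorphism classes of inclusions $L\subset\Lambda$, of the quotients of $\ZZ(\Lambda)$ by the isometries of $\Lambda$ fixing $L$ pointwise. These isometries act freely, and the stabilizer of a connected component is finite. So each connected component $Y$ of $\YY(L)$ is smooth and projective of dimension $t_{\Lambda_Y}/2-1$, and the excess is given by
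$$
j(\Lambda)=t_\Lambda/2+r-m.
$$
By the uniformization theorem of \cite{HP}, the map $\pi:\YY(L)\to\ZZ(L)$ is finite and unramified. Its image is the supersingular locus.

\subsection{Flatness}\label{ss:flat}

From now on $1\le r\le n+1$.

\begin{Lem}\label{Lem:finite height}
The nonsupersingular locus of $\ZZ(L)_k$ has dimension at most $n-r$.
\end{Lem}

\begin{proof}
Let $z\in\M(k)$ be nonsupersingular. The sum of the negative Newton slopes of $N$ is a negative integer, and it is at least $-1$ because the Newton polygon lies above the Hodge polygon. The corresponding break point therefore lies on the Hodge polygon. By \cite[Theorem 1.6.1]{Katz}, $N$ is the direct sum of its parts of negative, zero and positive slope, and the middle summand is $N^{F=1}\otimes W$. As $F$ is bijective on that summand, $N^{F=1}\otimes k$ injects into $(N/pN)/\Fil^1$.

Now suppose $z$ comes from a point of $\ZZ(L)$, and put $L'=V(A_z)\cap L_\Q$. By \S\ref{ss:cycles}(b),(c), the closed subscheme $\ZZ(L')_k$ contains this point and is smooth of dimension $n-r$ there. There are only finitely many $L'$, and the lemma follows.
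\end{proof}

Write $L=L_0\perp L_1$ with $L_0$ self-dual and $Q(L_1)\subset p\Z_{(p)}$, and set
$$
s=\rank L_1,\qquad h=r+s-m .
$$
Since $\rank L_0<m$, we may write $V/pV\cong L_0/pL_0\perp V_1$. The space $V_1$ has dimension $2s-h$. There is an injective isometry $L/pL\to V/pV$ exactly when $V_1$ has a totally isotropic subspace of dimension $s$. This happens exactly when either $h<0$, or $h=0$ and $V_1$ is split.

\begin{Def}
We call $L$ \emph{liftable} if there is an injective isometry $L/pL\to V/pV$. We call $L$ \emph{critical} if $h=0$ and $V_1$ is not split.
\end{Def}

Thus $L$ is liftable, or is critical, or has $h>0$. For a vertex lattice $\Lambda\supset L$ write $U_\Lambda=L_0/pL_0\perp U_1$. The image of $L_1$ in $U_1$ is totally isotropic. From (\ref{witt}) and Witt cancellation we obtain
\begin{equation}\label{U1}
V_1\cong U_1\perp\Omega_\Lambda,\qquad \dim U_1=2s-h-t_\Lambda=h-2j(\Lambda).
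\end{equation}

\begin{Prop}\label{Prop:flat}\
\begin{enumerate}
\item If $L$ is liftable, then $j(\Lambda)<0$ for all $\Lambda\supset L$, the special fiber of $\ZZ(L)$ has dimension at most $n-r$, and $\ZZ(L)$ is a flat local complete intersection.
\item If $L$ is not liftable, consider the components $Y\subset\YY(L)$ for which $U_1$ is anisotropic. Their images cover the supersingular locus of $\ZZ(L)$. They have a common excess $j\ge0$, and $j=0$ if $L$ is critical. The map $\pi$ sends them birationally onto distinct vertical components of $\ZZ(L)$, and every vertical component arises in this way.
\end{enumerate}
\end{Prop}

\begin{proof}
By (\ref{U1}) we have $j(\Lambda)\le h/2$, and equality forces $V_1\cong\Omega_\Lambda$ to be nonsplit. So $j(\Lambda)<0$ if $L$ is liftable, and with Lemma \ref{Lem:finite height} this bounds the dimension of the special fiber. Then $\ZZ(L)$ has no vertical component. It is therefore a local complete intersection, has no embedded component, and is flat.

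Suppose $L$ is not liftable, so that $h\ge0$. Given $\Lambda\supset L$, choose a maximal totally isotropic $I\subset U_1$ containing the image of $L_1$. The vertex lattice attached to $I$ contains $L$, and its space $U_1$ is anisotropic. This proves the covering statement.

By (\ref{U1}) the Witt class of $U_1$ does not depend on $\Lambda$, so all anisotropic $U_1$ give the same excess $j$. If $j<0$, then $2\ge\dim U_1\ge h+2$. In that case $h=0$ and $V_1$ is the sum of two nonsplit spaces, so is split, a contradiction. Hence $0\le j\le h/2$.

The special fiber of $\ZZ(L)^\hor$ and the nonsupersingular locus of $\ZZ(L)_k$ both have dimension at most $n-r$. So the images of these $Y$ are precisely the vertical components. If $U_1$ is anisotropic, no smaller vertex lattice contains $L$. The fiber of the unramified map $\pi$ over a general point of $\pi(Y)$ is thus a single reduced point, which proves the remaining claims.
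\end{proof}

\section{Local equations}\label{s:local}

Throughout this section we fix a supersingular point $z\in\M(k)$. Let $R$ be the completed local ring of $\M$ at $z$, let $\m$ be its maximal ideal, and put $\Lambda=V(A_z)$. We construct a formal group $G$ over $R$ and a homomorphism $f:\Lambda\to G(\m)$ such that $f(x)=0$ is the locus to which $x$ deforms. We then compute the linear terms of $f$ and of the Hasse invariants of $G$.

\subsection{The universal display}

Let $D$ be the Dieudonn\'e module of $A_z$. Then $N$ is a direct summand of $\mathrm{End}_W(D)$, and $F$ acts on $N[1/p]$ by conjugation. A cocharacter of $\mathrm{GSpin}(N)$ which splits the Hodge filtration gives gradings
$$
D=D^1\oplus D^0,\qquad N=We_+\oplus N^0\oplus We_- .
$$
Here $e_\pm$ is isotropic of degree $\pm1$, we have $\langle e_+,e_-\rangle=1$, and $e_-$ maps $D^1$ isomorphically onto $D^0$. Moreover
\begin{equation}\label{position}
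F^{-1}N=p^{-1}We_+\oplus N^0\oplus pWe_- .
\end{equation}
Put $N^{\ge0}=We_+\oplus N^0$, and let $\lambda(y)=\langle y,e_+\rangle$ be the coefficient of $e_-$ in $y$.

By \cite[\S1.5 and Proposition 2.3.5]{Kis} we may identify $R$ with $W[[\tau_1,\dots,\tau_n]]$, with Frobenius lift $\tau_i\mapsto\tau_i^p$, so that the following holds. The Dieudonn\'e module over $R$ is $D\otimes R$, with filtration $D^1\otimes R$ and Frobenius $gF$, where $g$ is the tautological point of the opposite unipotent subgroup. If $e_1,\dots,e_n$ is a basis of $N^0$ and $\tau=\sum\tau_ie_i$, then $g$ acts on $N\otimes R$ by
\begin{equation}\label{unipotent}
g(y)=y+\langle y,e_-\rangle\tau-\langle y,\tau\rangle e_--\langle y,e_-\rangle Q(\tau)e_- .
\end{equation}

Write ${}^F\mu$ and ${}^V\mu$ for the Frobenius and Verschiebung of a Witt vector $\mu$, and $[a]$ for a Teichm\"uller lift. For an $R$-algebra $B$ put $I_B={}^VW(B)$. We regard $W(B)$ as an $R$-algebra through the Frobenius equivariant section $R\to W(R)$, which sends $\tau_i$ to $[\tau_i]$. Let $B$ be a quotient of $R$. Base change as in \cite{Zi1} gives a display
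$$
D_B=D\otimes W(B),\qquad \Fil D_B=D^1\otimes W(B)\oplus D^0\otimes I_B,\qquad F_1:\Fil D_B\to D_B .
$$
It is nilpotent because $z$ is supersingular. Suppose $B$ is Artinian. By the Serre--Tate theorem and \cite[Theorem 9]{Zi2}, an element of $\Lambda$ deforms to $B$ if and only if it lifts to an endomorphism of this display. Such a lift is unique.

For any $R$-algebra $B$ set $N_B=N\otimes W(B)$ and $\Fil N_B=\{y:\lambda(y)\in I_B\}$. Define a Frobenius-linear map $\Phi:\Fil N_B\to N_B$ by
$$
\Phi(y'+{}^V\mu\, e_-)=gF(y')+\mu\, gF(pe_-),\qquad y'\in N^{\ge0}\otimes W(B).
$$
If $B$ is a quotient of $R$, then each $y\in\Fil N_B$ preserves $\Fil D_B$, and
\begin{equation}\label{commute}
F_1(yv)=\Phi(y)F_1(v)\qquad\text{for } v\in\Fil D_B .
\end{equation}
Indeed, it suffices to check this over the torsion-free ring $W(R)$, where $F_1=p^{-1}gF$ and $\Phi$ is conjugation by $gF$. In particular a fixed point of $\Phi$ is an endomorphism of the display.

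\subsection{A formal group}

For a nilpotent $R$-algebra $\n$, let $\widehat W(\n)\subset W(\n)$ be the $W(R)$-module of Witt vectors with finitely many nonzero components. The functor $\widehat W$ is exact. Put $\widehat N(\n)=N\otimes\widehat W(\n)$, define $\Fil\widehat N(\n)$ and $\Phi$ as above, and set
$$
G(\n)=\operatorname{coker}\big(1-\Phi:\Fil\widehat N(\n)\to\widehat N(\n)\big).
$$

\begin{Lem}\label{Lem:formal group}
The map $1-\Phi$ is injective, and $a\mapsto[a]e_-$ is a bijection $\n\to G(\n)$.
\end{Lem}

\begin{proof}
Suppose first that $\n^2=0$. Then $\widehat W(\n)=\bigoplus_{i\ge0}{}^{V^i}[\n]$ is a direct sum of $W(R)$-modules, and Frobenius lowers the degree $i$. We must show that the additive map
$$
(y',\mu,a)\mapsto(1-\Phi)(y'+{}^V\mu\,e_-)+[a]e_-
$$
from $(N^{\ge0}\otimes\widehat W(\n))\oplus\widehat W(\n)\oplus\n$ to $\widehat N(\n)$ is bijective. In the source, give weight $i$ to the degree $i$ parts of $y'$ and $\mu$, and weight $-1$ to $a$. In the target, give weight $i$ to $N^{\ge0}\otimes{}^{V^i}[\n]$ and weight $i-1$ to ${}^{V^i}[\n]e_-$. The map does not increase weights. On associated graded groups it is
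$$
(y',\mu,a)\mapsto(y'-\mu b)+({}^V\mu+[a])e_-,
$$
where $b$ is the $N^{\ge0}$-component of $gF(pe_-)$. This is bijective.

In general choose an ideal $\mathfrak a$ with $\mathfrak a\n=0$ such that $\n/\mathfrak a$ has smaller order of nilpotence. By induction and the snake lemma, $1-\Phi$ is injective and $0\to G(\mathfrak a)\to G(\n)\to G(\n/\mathfrak a)\to0$ is exact. Since $[a+a']=[a]+[a']$ for $a\in\n$ and $a'\in\mathfrak a$, the bijectivity follows.
\end{proof}

Thus $G$ is given by a commutative one-dimensional formal group law over $R$, and we identify $G(\n)$ with $\n$ as a set.

Let $x\in\Lambda$. As $Fx=x$, by (\ref{position}) we may write $x=x'+p\gamma e_-$ with $x'\in N^{\ge0}$ and $\gamma\in W$. For an Artinian quotient $B$ of $R$ put $\hat x=x'+\gamma\cdot{}^V1\cdot e_-\in\Fil N_B$. Then $\Phi(\hat x)=gF(x)=g(x)$, so that
\begin{equation}\label{error}
\Phi(\hat x)-\hat x=(g-1)x+\gamma(p-{}^V1)e_- .
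\end{equation}
The Witt vector $p-{}^V1\in W(\Z_p)$ has ghost components $(p,0,0,\dots)$. Because $p$ is odd, induction shows that its $i$-th component is divisible by $p^{i+1}$. Together with (\ref{unipotent}), this shows that (\ref{error}) lies in $\widehat N(\m_B)$. Let $f(x)$ be its class in $G(\m_B)$. Passing to the limit over $B$ defines a group homomorphism
$$
f:\Lambda\to G(\m).
$$
It is $\Z_{(p)}$-linear, since integers prime to $p$ act invertibly on $G(\m)$.

Define a $W$-linear map
$$
\ell:N\cap F^{-1}N\to\m/\m^2,\qquad \ell(y)=\lambda(y)-\langle y,\tau\rangle .
$$
By (\ref{position}) it is surjective with kernel $pF^{-1}N$.

\begin{Prop}\label{Prop:equation}
An element $x\in\Lambda$ deforms to an Artinian quotient $B$ of $R$ if and only if $f(x)=0$ in $B$. In that case its lift is a fixed point of $\Phi$ in $\Fil N_B$. Moreover $f(x)\equiv\ell(x)\pmod{\m^2}$.
\end{Prop}

\begin{proof}
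By the definition of $f(x)$ there is a $y\in\hat x+\Fil\widehat N(\m_B)$ with
$$
\Phi(y)=y+[f(x)]e_- .
$$
Its reduction to $k$ is $x$. If $f(x)=0$ in $B$, then $y$ is an endomorphism of the display which lifts $x$.

Conversely, suppose that $x$ deforms to $B$ but $f(x)\ne0$ in $B$. After dividing by $\m f(x)$ we may assume that the nonzero ideal $\mathfrak a=f(x)B$ is killed by $\m$. Give $\mathfrak a$ the trivial divided powers. By \cite[Lemma 38]{Zi2}, $F_1$ extends to $\Fil D_B+[\mathfrak a]D_B$ with $F_1([\mathfrak a]D_B)=0$. By \cite[Theorem 44]{Zi2}, an endomorphism of the display over $B/\mathfrak a$ has a unique lift to $D_B$ commuting with the extended $F_1$.

The endomorphism $\Phi(y)=y+[f(x)]e_-$ is such a lift of $y\bmod\mathfrak a$. Indeed, it commutes with $F_1$ on $\Fil D_B$ by (\ref{commute}), and on $[\mathfrak a]D_B$ both composites vanish. So $\Phi(y)$ is the deformation of $x$, and it preserves $\Fil D_B$. Since $y$ preserves $\Fil D_B$, so does $[f(x)]e_-$. As $e_-:D^1\to D^0$ is an isomorphism, this forces $f(x)=0$, a contradiction.

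Finally take $B=R/\m^2$. Then $p-{}^V1=[p]$, and (\ref{error}) lies in $N\otimes[\m_B]$. The map $\Phi$ kills $N^{\ge0}\otimes[\m_B]$, so this submodule has trivial image in $G(\m_B)$. By (\ref{unipotent}) the coefficient of $e_-$ in (\ref{error}) is $[p\gamma-\langle x,\tau\rangle]=[\ell(x)]$.
\end{proof}

Let $\q\subset R$ be the ideal generated by $f(\Lambda)$. By the proposition, $R/\q$ is a completed local ring of $\ZZ(\Lambda)$. It is therefore a regular $k$-algebra of dimension $t_\Lambda/2-1$.

\subsection{Hasse invariants}\label{ss:hasse}

Define $w_i\in N\otimes R$ and $u_i=\lambda(w_i)\in R$ by the recursion
$$
w_0=pe_-,\qquad w_1=gF(w_0),\qquad w_{i+1}=gF(w_i-u_ie_-)\quad(i\ge1).
$$
In particular $u_0=p$. Write $[p]_G(X)\in R[[X]]$ for multiplication by $p$ on $G$.

\begin{Lem}\label{Lem:hasse}
For every $i\ge0$ the following hold.
\begin{enumerate}
\item $[p]_G(X)\equiv u_iX^{p^i}$ modulo $(u_0,\dots,u_{i-1},X^{p^i+1})$.
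\item $u_i\in\q$. Consequently $[p]_G(X)\equiv0\pmod\q$.
\item In $\m/\m^2$, the elements $u_0,\dots,u_i$ have the same span as $\ell(w_0),\ell(Fw_0),\dots,\ell(F^iw_0)$.
\end{enumerate}
\end{Lem}

\begin{proof}
Let $B$ be a quotient of $R/pR$, so that $p={}^V1$ in $W(B)$ and $\Phi(w_0)=w_1$. If $l\ge1$ and $u_l=0$ in $B$, then the image of $u_l$ in $W(B)$ is ${}^V\mu_l$ for some $\mu_l$. In that case
\begin{equation}\label{shift}
w_l\in\Fil N_B,\qquad\Phi(w_l)=w_{l+1}+\mu_lw_1 .
\end{equation}

Part (a) is clear for $i=0$. For $i\ge1$ take $B=R/(u_0,\dots,u_{i-1})$. By (\ref{shift}), the iterate $\Phi^{i-1}(w_1)$ is defined and lies in $w_i+\Fil N_B=[u_i]e_-+\Fil N_B$. Take $\n=XB[X]/(X^{p^i+1})$. In $G(\n)$ an element of $\Fil\widehat N(\n)$ has the same class as its image under $\Phi$. Hence in $G(\n)$ we have
$$
p[X]e_-={}^V[X^p]e_-=[X^p]w_1=[X^{p^2}]\Phi(w_1)=\dots=[X^{p^i}]\Phi^{i-1}(w_1)=[u_iX^{p^i}]e_- .
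$$
The last equality holds because $\Phi$ kills $[X^{p^i}]\Fil N_B$.

For (b) take $B=R/\q$. This ring is reduced, so $W(B)$ has no $p$-torsion. Passing to the limit in Proposition \ref{Prop:equation} embeds $\Lambda$ in the fixed points of $\Phi$ on $\Fil N_B$. The embedding is isometric, because the relation $x\circ x=Q(x)$ persists under deformation. Let $\widetilde\Lambda\subset\Fil N_B$ be the $W(B)$-span of the image; it is stable under $\Phi$. If $(x_a)$ is a basis of $\Lambda$ with dual basis $(x_a^\vee)$, then every $y\in N_B$ satisfies
$$
py=\sum_a\langle y,x_a\rangle\, px_a^\vee\in\widetilde\Lambda .
$$
So $w_0$ and $w_1=\Phi(w_0)$ lie in $\widetilde\Lambda$. If $w_l\in\widetilde\Lambda$ with $l\geq 1$, then $u_l=0$ in $B$, and $w_{l+1}\in\widetilde\Lambda$ by (\ref{shift}). This proves the first claim of (b), and the second follows from (a).

For (c), let $w_l(0)\in N$ be the value of $w_l$ at $\tau=0$. By (b) we have $u_l(0)\in pW$, so $w_l(0)\in N\cap F^{-1}N$. We have $w_1(0)=Fw_0$, and for $l\ge1$
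$$
w_{l+1}(0)=F\big(w_l(0)-p^{-1}u_l(0)w_0\big).
$$
So $w_0(0),\dots,w_i(0)$ have the same $W$-span as $w_0,\dots,F^iw_0$. The Frobenius of $R$ sends each $\tau_a$ into $(\tau_1,\dots,\tau_n)^2$, so for $l\ge1$ we have $w_l\equiv g(w_l(0))$ modulo this ideal. Now (\ref{unipotent}) gives $u_l\equiv\ell(w_l(0))\pmod{\m^2}$, and this also holds for $l=0$.
\end{proof}

Write $\Lambda=\Lambda_0\perp\Lambda_1$, with $\Lambda_0$ self-dual and $\Lambda_1=p\Lambda_1^\vee$. Let $2d=t_\Lambda$ be the rank of $\Lambda_1$. The height of $\q$ is then $\rank\Lambda_0+d$.

\begin{Lem}\label{Lem:transverse}
Suppose $\rho+\nu\le d$, and let $y_1,\dots,y_\nu\in\Lambda_1$ be linearly independent modulo $p\Lambda_1$. Then the elements
$$
u_0,\dots,u_{\rho-1},\quad f(y_1),\dots,f(y_\nu),
$$
together with the values of $f$ on a basis of $\Lambda_0$, are linearly independent in $\m/\m^2$.
\end{Lem}

\begin{proof}
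Write $N=(\Lambda_0\otimes W)\perp N_1$. Both $N_1$ and $F^{-1}N_1$ are self-dual and contain $\Lambda_1\otimes W$. Equip $\Omega=\Lambda_1\otimes k$ with the nondegenerate form $p^{-1}Q$, with bilinear form $(\ ,\ )$, and with the Frobenius $\varphi$ induced by $F$. The image $\KK\subset\Omega$ of $pF^{-1}N_1$ is Lagrangian, and $\ell$ induces an injection
$$
(\Lambda_0\otimes k)\oplus\Omega/\KK\to\m/\m^2 .
$$

The image $\bar w_0$ of $w_0\in pN$ in $\Lambda\otimes k$ lies in $\Omega$. By (\ref{position}) we have $pF^{-1}N+pN=pF^{-1}N+Ww_0$, that is, $\KK+\varphi\KK=\KK+k\bar w_0$. By induction,
$$
\KK_i:=\KK+\varphi\KK+\dots+\varphi^i\KK=\KK+k\bar w_0+\dots+k\varphi^{i-1}\bar w_0 .
$$
In view of Lemma \ref{Lem:hasse}(c) and Proposition \ref{Prop:equation}, we must show that $\dim\KK_\rho=d+\rho$ and that the $y_a$ are linearly independent modulo $\KK_\rho$.

The space $\KK$ contains no nonzero element of $\Lambda_1/p\Lambda_1$. Indeed, if $y\in\Lambda_1\cap pF^{-1}N$, then $y/p\in N^{F=1}=\Lambda\otimes\Z_p$. So $\KK$ contains no nonzero $\varphi$-stable subspace, and by duality it lies in no proper one. The chain $\KK_i$ therefore increases strictly until it reaches $\Omega$. Hence $\dim\KK_i=d+i$ for $0\le i\le d$.

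Choose $\epsilon\in\Omega$ such that $\varphi^{d-1}\epsilon$ spans the line $\KK_{d-1}^\perp=\KK\cap\dots\cap\varphi^{d-1}\KK$. Then $\varphi^l\epsilon\in\KK_\rho^\perp$ for $\rho\le l\le d-1$. The vectors $\epsilon,\dots,\varphi^{d-1}\epsilon$ lie in $\KK$. They are linearly independent, as otherwise their span would be $\varphi$-stable, so they form a basis of $\KK$.

If $y\in\Lambda_1/p\Lambda_1$ then $(\varphi^l\epsilon,y)=(\epsilon,y)^{p^l}$. So $(\epsilon,y)=0$ implies $y\in\KK^\perp=\KK$, and hence $y=0$. The elements $(\epsilon,y_a)\in k$ are thus linearly independent over $\F_p$, and the Moore matrix
$$
\big((\varphi^l\epsilon,y_a)\big)_{\rho\le l<\rho+\nu,\ 1\le a\le\nu}
$$
is invertible. This shows that the $y_a$ are linearly independent modulo $\KK_\rho$.
\end{proof}

\section{Vertical multiplicities: the critical case}

We keep the notation of \S\ref{s:local}. Our goal is the length at $\q$ of the special cycle attached to $\Lambda_0\perp L_1$, where $L_1\subset\Lambda_1$ has rank $d$. We impose the equations one at a time, and at each stage factor the new equation into regular parameters.

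\subsection{Level structures}

The following is Drinfeld's construction \cite[\S4]{Dr}, applied to a formal group whose special fiber has infinite height.

\begin{Lem}\label{Lem:level}
For $0\le\rho\le d$ there are complete regular local $R$-algebras $R_\rho$, with $R_0=R$, and $p$-torsion points $\theta_1,\dots,\theta_\rho\in G(\m_{R_\rho})$, with the following properties.
\begin{enumerate}
\item The cotangent space of $R_\rho$ is $\m/(\m^2,u_0,\dots,u_{\rho-1})\oplus k\theta_1\oplus\dots\oplus k\theta_\rho$.
\item Let $P_\rho(X)=\prod(X-\theta)$, where $\theta$ runs over the $p^\rho$ linear combinations of the $\theta_i$ in $G$. Then $[p]_G=P_\rho\Psi_\rho$ in $R_\rho[[X]]$, with $\Psi_\rho(X)\equiv u_\rho\pmod{(\m_{R_\rho},X)^2}$.
\item $R_{\rho+1}=R_\rho[[\theta_{\rho+1}]]/(\Psi_\rho(\theta_{\rho+1}))$ for $\rho<d$.
\end{enumerate}
\end{Lem}

\begin{proof}
Suppose $R_\rho$ is regular and satisfies (a). The roots of $P_\rho$ have distinct linear terms and are roots of $[p]_G$. As $R_\rho$ is a domain, $P_\rho$ divides $[p]_G$. By Lemma \ref{Lem:hasse}(b) the series $[p]_G$ vanishes modulo $\m_{R_\rho}$, and hence so does the quotient $\Psi_\rho$.

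Comparing coefficients of $X^{p^\rho}$ shows that $\Psi_\rho(0)$ is congruent, modulo $\m_{R_\rho}^2$, to the coefficient of $X^{p^\rho}$ in $[p]_G$. That coefficient is congruent to $u_\rho$ by Lemma \ref{Lem:hasse}(a), because $u_0,\dots,u_{\rho-1}\in\m_{R_\rho}^2$. This proves (b). If $\rho<d$, then $u_\rho\notin\m_{R_\rho}^2$ by Lemma \ref{Lem:transverse}, so the ring defined in (c) is regular and satisfies (a).
\end{proof}

Let $B$ be a quotient of $R$. A homomorphism from a $\rho$-dimensional $\F_p$-vector space to $G(\m_B)$ will be called a \emph{level structure} if it sends some basis to the images of $\theta_1,\dots,\theta_\rho$ under a local $R$-algebra map $R_\rho\to B$.

\subsection{The length calculation}

\begin{Prop}\label{Prop:length}
Let $L=\Lambda_0\perp L_1$, where $L_1\subset\Lambda_1$ has rank $d$. Then $\q$ is the only minimal prime over the ideal generated by $f(L)$. The length of $R_\q/f(L)R_\q$ is the number of lattices between $L$ and $\Lambda\cap L_\Q$.
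\end{Prop}

\begin{proof}
Choose a basis $x_1,\dots,x_d$ of $L_1$, and put $E_i=\Lambda_1\cap(\Q x_1+\dots+\Q x_i)$. For a sublattice $\Gamma\subset E_i$ of finite index, let $\rho(\Gamma)$ be the dimension of the $p$-torsion $(E_i/\Gamma)[p]$. The image of $\Gamma$ in $\Lambda_1/p\Lambda_1$ then has dimension $i-\rho(\Gamma)$. By induction on $i$ we attach to each such $\Gamma$ a prime $\p_\Gamma\subset\q$, containing $f(\Lambda_0)$ and $f(\Gamma)$, such that
\begin{itemize}
\item[(i)] $B_\Gamma=R/\p_\Gamma$ is regular, and $\p_\Gamma$ has height $\rank\Lambda_0+i$;
\item[(ii)] the image of $\p_\Gamma$ in $\m/\m^2$ is spanned by $f(\Lambda_0)$, $f(\Gamma)$ and $u_0,\dots,u_{\rho(\Gamma)-1}$;
\item[(iii)] $f:(E_i/\Gamma)[p]\to G(\m_{B_\Gamma})$ is a level structure.
\end{itemize}
For $i=0$ the ideal generated by $f(\Lambda_0)$ has these properties, by Lemma \ref{Lem:transverse}.

Let $i<d$, and let $\Gamma'\subset E_{i+1}$ have finite index. Put $\Gamma=\Gamma'\cap E_i$ and $\rho=\rho(\Gamma)$, and write $\Gamma'=\Gamma+\Z_{(p)}x$. We will define an element $\psi_{\Gamma'}\in\q B_\Gamma$ and set $B_{\Gamma'}=B_\Gamma/(\psi_{\Gamma'})$.

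Suppose first that $x\notin\Gamma+pE_{i+1}$, and put $\psi_{\Gamma'}=f(x)$. Here $(E_{i+1}/\Gamma')[p]=(E_i/\Gamma)[p]$, and the image of $x$ in $\Lambda_1/p\Lambda_1$ is not in the image of $\Gamma$. By (ii) and Lemma \ref{Lem:transverse} we have $\psi_{\Gamma'}\notin\m_{B_\Gamma}^2$. Properties (i)--(iii) for $\Gamma'$ follow.

Suppose next that $x\equiv py\pmod\Gamma$ with $y\in E_{i+1}$. Here
$$
(E_{i+1}/\Gamma')[p]=(E_i/\Gamma)[p]\oplus\F_py .
$$
Using the map $R_\rho\to B_\Gamma$ given by (iii), put $\psi_{\Gamma'}=\Psi_\rho(f(y))$. Since $[p]_G$ vanishes modulo $\q$, so does $\Psi_\rho$, and thus $\psi_{\Gamma'}\in\q B_\Gamma$. By Lemma \ref{Lem:level}(b) we have $\psi_{\Gamma'}\equiv u_\rho\pmod{\m_{B_\Gamma}^2}$. This class is nonzero by (ii) and Lemma \ref{Lem:transverse}, as $(\rho+1)+(i-\rho)\le d$. Properties (i) and (ii) for $\Gamma'$ follow, and (iii) follows from Lemma \ref{Lem:level}(c). In this case we also have, in $B_\Gamma$,
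\begin{equation}\label{one step}
f(x)=[p]_G(f(y))=\psi_{\Gamma'}\prod_{c}\big(f(y)-f(c)\big)=\mathrm{unit}\cdot\psi_{\Gamma'}\prod_cf(y-c),
\end{equation}
where $c$ runs over $(E_i/\Gamma)[p]$. This completes the construction.

We claim that in either case
\begin{equation}\label{factor}
f(x)=\mathrm{unit}\cdot\prod_{\Gamma''}\psi_{\Gamma''}\quad\text{in }B_\Gamma,
\end{equation}
the product being over all $\Gamma'\subset\Gamma''\subset E_{i+1}$ with $\Gamma''\cap E_i=\Gamma$. The claim does not depend on the choice of $x$, since $f(x)$ generates the ideal $f(\Gamma')B_\Gamma$. Each $\Gamma''/\Gamma$ is free of rank one. In the first case this forces $\Gamma''=\Gamma'$. In the second, each $\Gamma''\ne\Gamma'$ contains exactly one of the lattices $\Gamma+\Z_{(p)}(y-c)$. So (\ref{factor}) follows from (\ref{one step}) by induction on the index of $\Gamma'$.

Let $J_i$ be the ideal generated by $f(\Lambda_0)$ and $f(x_1),\dots,f(x_i)$. We show by induction that $R/J_i$ is a complete intersection whose cycle on $\operatorname{Spec}R$ is
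$$
[R/J_i]=\sum_{x_1,\dots,x_i\in\Gamma\subset E_i}[B_\Gamma].
$$
Assume this for some $i<d$. By (\ref{factor}), $f(x_{i+1})$ is nonzero in each $B_\Gamma$. It is therefore a nonzerodivisor in the Cohen--Macaulay ring $R/J_i$. The cycle of $R/J_{i+1}$ is then the sum of the divisors of $f(x_{i+1})$ on the $B_\Gamma$, by \cite[Lemma A.2.7]{Ful}. Applying (\ref{factor}) again gives the formula for $i+1$.

For $i=d$, each $\p_\Gamma\subset\q$ has the same height as $\q$, and so equals $\q$. The lattices $\Lambda_0\perp\Gamma$ which occur are exactly those between $L$ and $\Lambda\cap L_\Q$.
\end{proof}

\section{The vertical part in general}

We return to an arbitrary lattice $L$ of rank $1\le r\le n+1$, and to the notation of \S\ref{ss:flat}. In \S\ref{ss:primitive} we state the main formula in terms of primitive classes, and prove it when $h\le0$. In \S\ref{ss:excess} we reduce the case $h>0$ to the critical case.

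\subsection{Primitive classes}\label{ss:primitive}

We push classes forward along the closed immersions $\ZZ(L')\to\ZZ(L)$ without changing notation. Define the \emph{primitive classes} $\CC^\circ(L)\in\CH_{n+1-r}(\ZZ(L))$ recursively by
\begin{equation}\label{mobius}
\CC(L)=\sum_{L'}\CC^\circ(L'),
\end{equation}
where $L'$ runs over the overlattices of $L$. Let $\HH(L)$ be the sum of those components of $\ZZ(L)^\hor$ at whose geometric generic point $L$ is a direct summand of the lattice of special endomorphisms. The generic fibers of all the $\ZZ(L')$ are smooth of the same dimension, so
\begin{equation}\label{horizontal}
[\ZZ(L)^\hor]=\sum_{L'}\HH(L').
\end{equation}
By \S\ref{ss:cycles}(c), $\HH(L)=0$ unless $L$ is liftable.

\begin{Thm}\label{Thm:primitive}
We have
$$
\CC^\circ(L)=\HH(L)+\sum_{Y}a(L,\Lambda_Y)\cdot\pi_*\big(c_1(\omega^{-1})^{j(\Lambda_Y)}\cap[Y]\big),
$$
where $Y$ runs over the components of $\YY(L)$ of nonnegative excess. If $L$ is liftable the sum is empty, and if not then $\HH(L)=0$.
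\end{Thm}

\begin{proof}[Proof when $h\le0$]
Suppose $L$ is liftable. By Proposition \ref{Prop:flat} the sum is empty, and no closed subscheme $\ZZ(L')\subset\ZZ(L)$ has a vertical component. So $\CC(L')=[\ZZ(L')^\hor]$ for every overlattice $L'$. Comparing (\ref{mobius}) and (\ref{horizontal}) gives $\CC^\circ(L)=\HH(L)$.

Suppose $L$ is critical. By Proposition \ref{Prop:flat}, each $\ZZ(L')$ has pure dimension $n+1-r$, so $\CC(L')=[\ZZ(L')]$. The vertical components of $\ZZ(L')$ are the $\pi(Y)$, where $Y\subset\YY(L)$ has excess $0$ and $L'\subset\Lambda_Y$.

For such a $Y$ we have $U_1=0$ by (\ref{U1}). So $a(L,\Lambda_Y)=1$, and $\Lambda_Y=L_0\perp\Lambda_1$ with $\Lambda_1=p\Lambda_1^\vee$ of rank $2s$. Moreover $L'=L_0\perp L_1'$ with $L'_1\subset\Lambda_1$ of rank $s$. Choose a point of $Y$ at which $V(A_z)=\Lambda_Y$. By Proposition \ref{Prop:equation}, the completed local rings of $\ZZ(L')$ and $\pi(Y)$ there are $R/f(L')R$ and $R/\q$. So by Proposition \ref{Prop:length}, the multiplicity of $\pi(Y)$ in $\ZZ(L')$ is the number of overlattices of $L'$ contained in $\Lambda_Y$. Therefore
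$$
\CC(L')=\sum_{L''\supset L'}\Big(\HH(L'')+\sum_{Y:\ L''\subset\Lambda_Y}\pi_*[Y]\Big)
$$
for every overlattice $L'$ of $L$. Comparison with (\ref{mobius}) gives the claim.
\end{proof}

\subsection{Excess intersection}\label{ss:excess}

Assume now that $h>0$. Choose a self-dual lattice $S$ of rank $h$ such that, with $\bar S=S/pS$, the $2s$-dimensional space $V_1\perp\bar S$ is not split. This is only a condition on the determinant of $\bar S$. Then $L$ is critical with respect to $V^\sharp=V\perp S$.

By \S\ref{ss:cycles}(d), $\ZZ(L)$ is the open and closed subscheme of $\ZZ^\sharp(L)\times_{\M^\sharp}\M$ on which $L$ is orthogonal to $S$.

\begin{Lem}\label{Lem:pullback}
The restriction of $i^!\CC^{\sharp\circ}(L)$ to $\ZZ(L)$ is $\CC^\circ(L)$.
\end{Lem}

\begin{proof}
Let $x_1,\dots,x_r$ be a basis of $L$. The divisors $\ZZ^\sharp(\Z_{(p)}x_a)$ are flat over $W$ by Proposition \ref{Prop:flat}. So the map $\delta$ from their product over $W$ to $(\M^\sharp)^r$ is \'etale locally a regular immersion. Regard $\M^\sharp$ and $\M$ as schemes over $(\M^\sharp)^r$ through the diagonal. Then $\CC^\sharp(L)$ is the restriction of $\delta^![\M^\sharp]$ to $\ZZ^\sharp(L)$, and $\CC(L)$ is the restriction of $\delta^![\M]$ to $\ZZ(L)$.

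Refined Gysin maps commute \cite[Theorem 6.4]{Ful}, and $i^![\M^\sharp]=[\M]$. Hence $i^!\CC^\sharp(L)$ restricts to $\CC(L)$. The same holds for each overlattice. Since $i^!$ commutes with proper pushforward, the lemma follows from (\ref{mobius}).
\end{proof}

Let $\YY^\sharp$ be the union of the components of $\YY^\sharp(L)$ whose lattices have type $2s$. It is smooth over $k$ of dimension $s-1$. The critical case of Theorem \ref{Thm:primitive} says that $\CC^{\sharp\circ}(L)=\pi^\sharp_*[\YY^\sharp]$. Set
$$
\mathcal X=\YY^\sharp\times_{\ZZ^\sharp(L)}\ZZ(L).
$$
This is open and closed in $\YY^\sharp\times_{\M^\sharp}\M$. It classifies $T$-points of $\ZZ(L)$ together with a vertex lattice $\Lambda^\sharp$ of type $2s$ such that $L\subset\Lambda^\sharp\subset V(A_T)\perp S$. The overlattice $\Lambda^\sharp+S$ has the form $\Lambda\perp S$ for a vertex lattice $\Lambda$ with $L\subset\Lambda\subset V(A_T)$. Sending $\Lambda^\sharp$ to $\Lambda$ defines a morphism $\mathcal X\to\YY(L)$.

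\begin{Lem}\label{Lem:degree}
The morphism $\mathcal X\to\YY(L)$ is finite \'etale, of degree $a(L,\Lambda_Y)$ over the component $Y$.
\end{Lem}

\begin{proof}
Fix $\Lambda\supset L$ and put $j=j(\Lambda)$. The possible $\Lambda^\sharp\subset\Lambda\perp S$ correspond to the totally isotropic subspaces $I\subset U_\Lambda\perp\bar S$ such that
$$
2\dim I=2s-t_\Lambda,\qquad I\text{ is orthogonal to the image of }L,\qquad I\cap U_\Lambda=0 .
$$
The third condition says that $I^\perp+\bar S$ is the whole space, that is, $\Lambda^\sharp+S=\Lambda\perp S$. These subspaces form a finite locally constant sheaf of sets on $\YY(L)$. So the morphism is finite \'etale, and it remains to count them.

Orthogonality to $L_0$ means that $I\subset U_1\perp\bar S$. By (\ref{U1}) this space has dimension $2s-t_\Lambda=2(h-j)$, so $I$ is a Lagrangian in it. Orthogonality to $L_1$ then means that the image of $L_1$ lies in $I$. Since $I\cap U_1=0$, that image must be zero. The image of $L_1$ is the radical of the image of $L$, so there is no such $I$ if $U=U(L,\Lambda)$ is degenerate.

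If $U$ is nondegenerate then $U=U_1$, and we must count the Lagrangians $I\subset U\perp\bar S$ with $I\cap U=0$. As $I=I^\perp$, the last condition is equivalent to surjectivity of the projection $I\to U$. Its kernel $J=I\cap\bar S$ then has dimension $(h-j)-(h-2j)=j$. In particular there is no such $I$ if $j<0$. The quotient $I/J$ is the graph of an isometry from $(U,-Q)$ onto $J^\perp/J$, where $J^\perp$ is taken in $\bar S$. Conversely, a totally isotropic $J\subset \bar S$ of dimension $j$, together with such an isometry, determines $I$.

Both $\Omega_\Lambda$ and $U\perp\Omega_\Lambda\perp\bar S\cong V_1\perp\bar S$ are nonsplit, so $U\perp\bar S$ is split. For $j\ge0$ it follows that $\bar S\cong(U,-Q)\perp\mathbb H^j$. By Witt's theorem each $J$ admits exactly $|\Or(U)|$ isometries, and the total is (\ref{weight}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:primitive} when $h>0$]
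Let $\mathcal X_0$ be a connected component of $\mathcal X$ lying over $Y$, and put $j=j(\Lambda_Y)$. By Lemma \ref{Lem:degree} it is smooth of dimension $t_{\Lambda_Y}/2-1$. The unramified map $\mathcal X_0\to\YY^\sharp$ is therefore \'etale locally a regular immersion, of codimension $s-t_{\Lambda_Y}/2=h-j$.

Its conormal bundle is a quotient of the pullback $S\otimes\omega$ of the conormal bundle of $i$. The quotient map is given by the obstructions of \S\ref{ss:cycles}(b). An element of $S\cap\Lambda^\sharp$ extends over $\YY^\sharp$ \'etale locally, so its obstruction vanishes. Hence the conormal bundle is a quotient of
$$
\big(S/(S\cap\Lambda^\sharp)\big)\otimes\omega .
$$
The group $S/(S\cap\Lambda^\sharp)\cong(\Lambda\perp S)/\Lambda^\sharp$ is constant on $\mathcal X_0$, and is an $\F_p$-vector space of dimension $\dim I=h-j$. Comparing ranks shows that the displayed bundle is the conormal bundle. The excess bundle is therefore a sum of $j$ copies of $\omega^{-1}$. By the excess intersection formula \cite[Theorem 6.3]{Ful}, the restriction of $i^![\YY^\sharp]$ to $\mathcal X_0$ is $c_1(\omega^{-1})^j\cap[\mathcal X_0]$.

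By Lemma \ref{Lem:pullback}, $\CC^\circ(L)$ is the pushforward to $\ZZ(L)$ of the sum of these classes. Lemma \ref{Lem:degree} and the projection formula complete the proof.
\end{proof}

\begin{Cor}\label{Cor:main}
The formula of Theorem \ref{ThmC} holds.
\end{Cor}

\begin{proof}
For an overlattice $L'$, the scheme $\YY(L')$ is the union of the components $Y\subset\YY(L)$ with $L'\subset\Lambda_Y$. Now sum Theorem \ref{Thm:primitive} over all $L'$, and use (\ref{mobius}) and (\ref{horizontal}).
\end{proof}

\begin{Cor}\label{Cor:mult}
A vertical component $\pi(Y)\subset\ZZ(L)$ of dimension $n+1-r$ has multiplicity $\sum_{L'}|\Or(U(L',\Lambda_Y))|$, where $L\subset L'\subset\Lambda_Y\cap L_\Q$. Each space $U(L',\Lambda_Y)$ is anisotropic.
\end{Cor}

\begin{proof}
By Proposition \ref{Prop:flat}, all components of $\ZZ(L)$ have dimension $n+1-r$. So $\CC(L)=[\ZZ(L)]$, and $\CH_{n+1-r}(\ZZ(L))$ is free on the components. The $Y$ which occur in Theorem \ref{ThmC} are those with $U_1$ anisotropic. They have excess $0$ and map birationally onto distinct components. Each $U(L',\Lambda_Y)\subset U_1$ is anisotropic, hence nondegenerate, and so $a(L',\Lambda_Y)=|\Or(U(L',\Lambda_Y))|$. The orthogonal group of an anisotropic space over $\F_p$ of dimension $0$, $1$ or $2$ has order $1$, $2$ or $2(p+1)$.
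\end{proof}

\subsection{Examples}\label{ss:examples}

Take $n=2$ and $r=3$, with $V/pV$ split. The supersingular points are isolated, each $U_\Lambda$ is an anisotropic plane, and Theorem \ref{ThmB} computes the lengths studied in \cite{GK}. For instance, suppose $L\subset\Lambda$ has an orthogonal basis with valuations $(1,1,2)$. Its only other overlattice has valuations $(0,1,1)$. The length is thus $2(p+1)+2$, in agreement with the Gross--Keating formula.

Take $n=r=3$, which includes the case of one-cycles on a Siegel threefold. The vertical components are curves, with $\dim U_\Lambda=1$. The multiplicity of such a curve is the number of lattices between $L$ and $\Lambda\cap L_\Q$, where those contained in $p\Lambda^\vee$ are counted twice.

Take $n$ even, with $V/pV$ nonsplit, and suppose $Q(L)\subset p\Z_{(p)}$. If $r=n/2+1$ then $L$ is critical. The multiplicity of a vertical component is then the number of subgroups of the finite abelian $p$-group $(\Lambda\cap L_\Q)/L$. If $r=n/2+2$ the vertical components have excess one, and
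$$
\CC^\circ(L)=2\sum_{t_{\Lambda_Y}=n+2}\pi_*\big(c_1(\omega^{-1})\cap[Y]\big)+2(p-1)\sum_{\substack{t_{\Lambda_Y}=n\\ L\subset p\Lambda_Y^\vee}}\pi_*[Y].
$$

\end{document}
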